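\documentclass{amsart}
\usepackage{amsmath,amssymb,enumerate}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\I}{\mathrm{i}}
\newcommand{\E}{\mathrm{e}}
\newcommand{\id}{\mathbb{I}}
\newcommand{\md}{\mathrm{mod}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\out}{\mathrm{out}}
\newcommand{\inn}{\mathrm{in}}
\newcommand{\la}{\lambda}
\newcommand{\ka}{\kappa}
\newcommand{\B}{\mathcal{B}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\Ai}{Ai}

\title[The Riemann problem for the good Boussinesq equation]{Shock and rarefaction waves for the good Boussinesq equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

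\begin{abstract}
We determine the long-time behaviour of solutions of the good Boussinesq equation whose initial data join two stable constant states. The Lax operator is assumed to be disconjugate for an interval of spectral parameters. We prove that the solution is global and splits into two waves, each of them a rarefaction fan or a modulated elliptic shock. Between them lies a constant state carrying finitely many solitons. Inside the waves the error is $O(t^{-1})$, and the phase of the oscillations is given explicitly. The data need not be small, and no generic conditions are imposed on the scattering data.
\end{abstract}
\maketitle

\section{Introduction}

The good Boussinesq equation $u_{tt}=2(u^2)_{xx}-\frac13u_{xxxx}$, also called the nonlinear string equation, is a basic integrable model for dispersive waves that travel in both directions. We write it as the system
\begin{equation}\label{bsq}
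u_t=-\tfrac23v_x,\qquad v_t=\tfrac12u_{xxx}-6uu_x .
\end{equation}
Its Lax operator has order three \cite{Z}, and the inverse scattering transform was developed in \cite{DTT}, \cite{CL1}. The long-time behaviour of the Boussinesq equation appears in Deift's list of open problems \cite{D}. Here we consider the \emph{Riemann problem}, in which $(u,v)$ has different limits as $x\to\pm\infty$.

For the Korteweg--de Vries (KdV) equation, Gurevich and Pitaevskii \cite{GP} predicted that a step turns into a rarefaction fan or a modulated elliptic wave. This has been proved with the Deift--Zhou method for Riemann--Hilbert (R-H) problems \cite{DZ}, \cite{DVZ}, see \cite{AELT}, \cite{EGKT}, \cite{EPT}, \cite{P}. Similar results hold for other equations with $2\times2$ Lax pairs (e.g.~\cite{J}, \cite{KM}). For bidirectional systems like \eqref{bsq}, formal modulation theory predicts two waves, with one Riemann invariant conserved across each of them \cite{GM}, \cite{El}. The rigorous results for the Boussinesq equation that we know of concern decaying data. Charlier, Lenells and Wang \cite{CLW} treated Schwartz solutions of \eqref{bsq}, assuming global existence, absence of solitons and generic behaviour at the spectral origin. A Painlev\'e region was analysed in \cite{WZ}, and the ill-posed version of the equation in \cite{CL2}.

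In this paper we solve the Riemann problem for \eqref{bsq}, for smooth data that are constant near $\pm\infty$. Solutions of \eqref{bsq} can blow up \cite{FST}, so some hypothesis is needed. Ours is that the Lax operator is disconjugate. This holds for all steps that are small in $C^1$ and for many large ones. Theorem \ref{main} gives the asymptotics of $u$ and $v$ on every ray $x/t=\mathrm{const}$, apart from the at most four rays that bound the two waves. In particular it confirms the predictions of modulation theory.

Three points differ from the KdV case. First, the Lax operator is not self-adjoint. We use disconjugacy to obtain global existence, and total positivity \cite{GK} to show that the eigenvalues are real (for the cubic string, cf.~\cite{LS}). Second, the $g$-function lives on a three-sheeted surface, and one has to show that the Whitham equation is solvable and that all exponentials have the correct sign. Counting zeros of a differential, as for KdV \cite{Lev}, does not compare different sheets. We count the zeros of its discriminant instead. Third, the R-H problem has a natural vector solution, while error estimates need an invertible matrix. For KdV this was overcome with the $x$-derivative of the vector solution in \cite{GGJM}, and with a second symmetric solution that has a pole at infinity in \cite{P}. We take two additional rows with poles at infinity, namely those of the Wronski matrix. The resulting model solution is invertible for all $x$ and $t$.

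The paper is organized as follows. Section 2 contains the assumptions and the scattering theory. In Section 3 we construct the $g$-function. The model problem is solved in Section 4 and the local parametrix problem in Section 5. The main result is stated and proved in Section 6, and Section 7 comments on its scope. The two appendices contain the proofs of global existence and of the properties of the discrete spectrum.

\section{Preliminaries}

\subsection{Initial data}
System \eqref{bsq} is the compatibility condition of
\begin{equation}\label{lax}
L\psi:=\psi_{xxx}-3u\psi_x+(v-\tfrac32u_x)\psi=\la\psi,\qquad \psi_t=\psi_{xx}-2u\psi .
\end{equation}
By a \emph{state} we mean a constant solution with $u=c^2$, $c>0$. Its symbol $p(\ka)=\ka^3-3u\ka+v$ has the critical values
\[
\alpha=v-2c^3,\qquad \beta=v+2c^3 .
\]
These are the Riemann invariants of the dispersionless system, and every pair $\alpha<\beta$ determines a state. We assume the following throughout.
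\begin{enumerate}
\item[(A1)] The initial data $u_0,v_0$ are real and smooth, and they equal a state $(u_\pm,v_\pm)$ for large $\pm x$.
\item[(A2)] For all $\la$ in some nonempty open real interval, the equation $L\psi=\la\psi$ at $t=0$ is disconjugate. That is, no nontrivial real solution has three zeros on $\R$, counted with multiplicity.
\end{enumerate}
Put $\alpha_{\max}=\max\alpha_\pm$, $\beta_{\min}=\min\beta_\pm$ and $\beta_{\max}=\max\beta_\pm$. For real $\la\notin[\alpha_\pm,\beta_\pm]$ there are oscillating solutions, so the interval in (A2) lies in $(\alpha_{\max},\beta_{\min})$. In particular $\alpha_+<\beta_-$. The state with the invariants $(\alpha_+,\beta_-)$ is called the \emph{middle state} and is marked by a star, as in $u_*,v_*,p_*$.

\begin{remark}
An equation is disconjugate if its characteristic roots, with the coefficients frozen at $x$, are real and separated by constants independent of $x$ \cite{H}, \cite{Le}. Taking the constants $\pm(\min u_0)^{1/2}$, we see that (A2) holds if $u_0>0$ and
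\[
\max(v_0-\tfrac32u_0')-\min(v_0-\tfrac32u_0')<4(\min u_0)^{3/2}.
\]
Moreover, any two states with $\alpha_{\max}<\beta_{\min}$ are joined by data satisfying (A1) and (A2), see Remark \ref{examples}.
\end{remark}

The reflection
\begin{equation}\label{refl}
(u,v)(x,t)\mapsto(u,-v)(-x,t)
\end{equation}
maps $L$ to $-L$. It preserves \eqref{bsq}, (A1) and (A2), and it takes the middle state to the middle state. Hence it suffices to study $x\ge0$.

\subsection{Scattering transform}
For a given state let $\ka_1,\ka_2,\ka_3$ be the roots of $p(\ka)=\la$, ordered by increasing real part. Distinct roots satisfy $\ka^2+\ka\ka'+\ka'^2=3u>0$, so their real parts agree only if they are complex conjugates. Thus $\ka_1$ and $\ka_2$ are exchanged across $[\beta,\infty)$, $\ka_2$ and $\ka_3$ are exchanged across $(-\infty,\alpha]$, and there are no other cuts. The cube roots $k_1,k_2,k_3$ of $\la$ are ordered in the same way. Then $\ka_j=k_j+u/k_j+O(k_j^{-2})$.

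We identify a solution $\psi$ with the column $(\psi,\psi_x,\psi_{xx})^\top$. At $t=0$ let $f^\pm(x,\ka)$ be the solution of $L\psi=p_\pm(\ka)\psi$ that equals $\E^{\ka x}$ for large $\pm x$. It is entire in $\ka$. The Jost solutions $f_j^\pm=f^\pm(\cdot,\ka_j^\pm(\la))$ form matrices $F^\pm$, whose determinants $W^\pm$ satisfy
\[
(W^\pm)^2=27(\la-\alpha_\pm)(\beta_\pm-\la).
\]
Define
\[
F^+=F^-S,\qquad T=S^{-1},\qquad a_1=S_{11},\qquad a_3=T_{33}.
\]
By Cramer's rule,
\begin{equation}\label{minor}
S_{11}S_{22}-S_{12}S_{21}=a_3W^+/W^- .
\end{equation}
The function $a_1$ is holomorphic off $[\beta_{\min},\infty)$, and $a_3$ is holomorphic off $(-\infty,\alpha_{\max}]$. Both are real at the real points of their domains.

In the basis $(1,k_j,k_j^2)^\top$ the equation $L\psi=\la\psi$ reads
\begin{equation}\label{diag}
y_x=\big(\diag(k_1,k_2,k_3)+O(|\la|^{-1/3})\big)y .
\end{equation}
We integrate it over a bounded interval outside which the data are constant. Gronwall's inequality gives $S,T=O(\exp C|\la|^{1/3})$ for large $\la$. Applied in the direction in which $\E^{k_1x}$ or $\E^{k_3x}$ dominates, it gives
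\begin{equation}\label{ainf}
a_1,\,a_3=1+O(|\la|^{-1/3}),\qquad \la\to\infty,
\end{equation}
uniformly up to the cuts. The next theorem is proved in the appendices.

\begin{theorem}\label{prelim}
There is $\la_0\in(\alpha_{\max},\beta_{\min})$ such that the following holds.
\begin{enumerate}[(i)]
\item System \eqref{bsq} has a unique solution with $(u-u_0,v-v_0)\in C([0,\infty);H^n(\R))$ for all $n$.
\item Extend $f^\pm$ to $t>0$ as solutions of \eqref{lax}. Then $f_1^+(x,t,\la_0)>0$ for all $x$ and $t\geq0$.
\item The zeros $\la_1,\la_2,\dots$ of $a_1$ are finite in number and simple, and they lie in $(\la_0,\beta_{\min})$. The zeros of $a_3$ lie in $(\alpha_{\max},\la_0)$.
\end{enumerate}
\end{theorem}

With this extension $S$ and $W^\pm$ do not depend on $t$. For fixed $(x,t)$ and large $\la$ we have $F^\pm=O(\exp C|\la|^{2/3})$.

By (iii) and \eqref{ainf}, $a_3>0$ on $[\la_0,\infty)$. Let $\la>\beta_{\min}$, $\la\ne\beta_{\max}$, and take boundary values from above. If $\beta_+<\la<\beta_-$, then $S_{12}=\overline{S_{11}}$. If $\beta_-<\la<\beta_+$, then $S_{21}=\overline{S_{11}}$. If $\la>\beta_{\max}$, then $S_{22}=\overline{S_{11}}$ and $S_{21}=\overline{S_{12}}$. So \eqref{minor} shows that
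\begin{equation}\label{nonzero}
a_1\ne0\ \text{ in all three cases},\qquad |S_{12}|<|a_1|\ \text{ for }\la>\beta_{\max}.
\end{equation}

Following \cite{BDT}, we work with the matrix $\Psi=(\psi_1,\psi_2,\psi_3)$, where
\[
\psi_1=f_1^+,\qquad \psi_2=f_2^+-\frac{S_{12}}{a_1}f_1^+,\qquad \psi_3=\frac{f_3^-}{a_3}.
\]
It is holomorphic for nonreal $\la$ and meromorphic across $(\alpha_{\max},\beta_{\min})$, and $\det\Psi=W^+$. At $t=0$ and for nonreal $\la$, the solution $\psi_j$ is asymptotic to $\E^{\ka_j^+x}$ at $+\infty$ and to a nonzero multiple of $\E^{\ka_j^-x}$ at $-\infty$.

\begin{lemma}\label{infty}
Fix $(x,t)$, let $\la\to\pm\I\infty$ and put $k=k_j$. Then $\psi=\psi_j$ satisfies $\psi=\E^{kx+k^2t}(1+o(1))$ and
\begin{equation}\label{recover}
\frac{\psi_x}{\psi}=k+\frac uk+O(k^{-2}),\qquad
\frac{\psi_{xx}}{\psi}=k^2+2u-\frac{2v}{3k}+O(k^{-2}).
\end{equation}
\end{lemma}

\begin{proof}
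On the imaginary axis the real parts of the $k_j$ differ by at least $\frac{\sqrt3}2|k|$. The coefficients of $L$ and all their derivatives are bounded on $\R\times[0,t]$. Hence \eqref{diag} can be diagonalized to any order in $1/k$. By the roughness of exponential dichotomies \cite{C2}, at each time there is exactly one line of solutions whose growth exponents at both ends are $\re k+o(1)$. On this line $\psi_x/\psi$ and $\psi_{xx}/\psi$ have uniform expansions in $1/k$. Substituting them into $L\psi=k^3\psi$ gives \eqref{recover}.

At time zero the line is spanned by $\psi_j$. The propagator of the second equation in \eqref{lax} and its inverse are bounded uniformly in $x$. So they preserve growth exponents, and $\psi_j$ spans the line at all times. At time zero and a fixed large $x$, the coefficient of $\E^{\ka_j^+x}$ in $\psi_j$ is one, and \eqref{recover} gives $\psi_j=\E^{kx}(1+o(1))$ there. It remains to integrate $\partial_x\log\psi_j=k+O(k^{-1})$ and $\partial_t\log\psi_j=k^2+O(k^{-1})$.
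\end{proof}

\section{The $g$-function}

\subsection{The Riemann surface}
To a parameter $b>\alpha_+$, $b\neq\beta_\pm$, we attach a set $\B$ as follows:
\[
\begin{array}{lll}
\text{Case I (middle region):}& b<\beta_{\min},& \B=[\beta_-,\infty),\\
\text{Case II (rarefaction):}& \beta_-<b<\beta_+,& \B=[b,\infty),\\
\text{Case III (shock):}& \beta_+<b<\beta_-,& \B=[\beta_+,b]\cup[\beta_-,\infty),\\
\text{Case IV (outer region):}& b>\beta_{\max},& \B=[\beta_+,\infty).
\end{array}
\]
Take three copies of the $\la$-plane. Glue sheets 1 and 2 crosswise along $\B$, and sheets 2 and 3 along $(-\infty,\alpha_+]$. The resulting compact surface $X_b$ has one point at infinity. A local coordinate there is $1/k$, where $k=k_j$ on sheet $j$. A subscript $j$ denotes the value of a function on sheet $j$.

In Cases I, II and IV we have $\B=[\beta,\infty)$. Then $X_b$ is the $\ka$-sphere of the state $(\alpha_+,\beta)$, which we call the \emph{model state}.

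In Case III the genus is one. Let $z=k^{-1}+O(k^{-2})$ be the flat coordinate. Complex conjugation on each sheet acts as $z\mapsto\bar z$ and fixes two ovals. One of them contains $\infty$, and the other lies over $[b,\beta_-]$ on sheets 1 and 2. Hence the period lattice is rectangular, with half-periods $\omega>0$ and $\omega'\in\I\R$, and the branch point $b$ has a coordinate $z_b\in\omega'+\R$. Let $\wp,\zeta,\sigma$ be the Weierstrass functions and $\eta=\zeta(\omega)$. The only pole of $\la$ is a triple pole at $z=0$, so
\begin{equation}\label{unif}
\la=-\tfrac12\wp'(z)+3s\wp(z)+s_0,\qquad k=z^{-1}+s-s^2z+O(z^2),
\end{equation}
with real numbers $s,s_0$. All these quantities depend analytically on $b$.

For $\xi\in\R$ let $h$ be the unique real harmonic function on $X_b\setminus\{\infty\}$ with
\[
h=\re(\xi k+k^2)+o(1),\qquad k\to\infty
\]
(cf.~\cite{Kr}). We have $h=\re g$, where in genus zero and one respectively
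\begin{equation}\label{g}
g=\xi\ka+\ka^2-2u,\qquad
g=(\xi+2s)\Big(\zeta(z)-\frac{\eta z}{\omega}\Big)+\wp(z)+s\xi-s^2 .
\end{equation}
Note that $h_1+h_2+h_3=0$ and $h_j(\bar\la)=h_j(\la)$. The differences $h_{21}=h_2-h_1$ and $h_{32}=h_3-h_2$ vanish on $\B$ and on $(-\infty,\alpha_+]$ respectively. As $\la\to\infty$ with $|\arg\la|\le\pi/4$,
\begin{equation}\label{hinf}
-h_{21}(\la),\ h_{32}(-\la)=(\sqrt3+o(1))\,|\la|^{2/3}\sin\big(\tfrac23|\arg\la|\big).
\end{equation}

\subsection{The Whitham equation}
We tie $b$ to the slope $\xi=x/t$ by
\begin{equation}\label{speed}
\xi(b)=\begin{cases}
\ka_3^*(b),&\text{Case I},\\
(2(b-\alpha_+))^{1/3},&\text{Case II},\\
-2s+\wp'(z_b)/(\wp(z_b)+\eta/\omega),&\text{Case III},\\
2\ka_3^+(b)-4u_+/\ka_3^+(b),&\text{Case IV}.
\end{cases}
\end{equation}
In Cases II and III this says that $dg$ vanishes at the branch point $b$.

\begin{theorem}\label{signs}
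The function \eqref{speed} is well defined and extends to an increasing homeomorphism of $(\alpha_+,\infty)$ onto $(c_*,\infty)$. For $\xi=\xi(b)$ the following holds.
\begin{enumerate}[(i)]
\item Every real $\la'>\alpha_+$ with $\la'\ne b$ has a complex neighbourhood in which $(b-\la')h_{21}>0$ off $\B$.
\item Every real $\la'<\min\B$ has a complex neighbourhood in which $h_{32}>0$ off $(-\infty,\alpha_+]$.
\item In Cases II--IV there is a conformal map $\varsigma$ near $b$, real on $\R$ and with $\varsigma(b)=0$, with the following property. In Case II, $h_{21}=\frac43\re\varsigma^{3/2}$, and in Case III, $h_{21}=-\frac43\re\varsigma^{3/2}$, where $\varsigma\le0$ on $\B$. In Case IV, $\varsigma'(b)>0$ and $g_2-g_1-\I\varsigma^2/2$ is an imaginary constant for $\im\la>0$.
\end{enumerate}
\end{theorem}

\begin{proof}
\emph{Step 1: genus zero.} Since $\ka_1+\ka_2+\ka_3=0$,
\begin{equation}\label{g0}
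g_2-g_1=(\ka_2-\ka_1)(\xi-\ka_3),\qquad g_3-g_2=(\ka_3-\ka_2)(\xi-\ka_1).
\end{equation}
On $(\alpha_+,\beta)$ the sign of $h_{21}$ is that of $\xi-\ka_3$. On the upper side of $(\beta,\infty)$ we have $\ka_2-\ka_1=-\I(3\ka_3^2-12u)^{1/2}$. So the upward normal derivative of $h_{21}$ is a positive multiple of $\xi-(2\ka_3-4u/\ka_3)$. The two functions subtracted from $\xi$ have positive derivatives in $\la$, and both equal $2c$ at $\beta$. This gives (i) and (iii). The same computation with $\ka_1<0$ gives (ii), for every $\xi\ge0$.

\emph{Step 2: the discriminant.} Consider Case III. Write $g=\xi g^{(1)}+g^{(2)}$. For the moment replace $g$ by a nontrivial real combination $\xi_1g^{(1)}+\xi_2g^{(2)}$ whose differential vanishes at the branch point $b$. Let a prime denote $d/d\la$, and set
\[
\Pi=(\la-\alpha_+)(\la-\beta_+)(\la-b)(\beta_--\la),\qquad
\Delta=\Pi^{3/2}\prod_{i<j}(g_j'-g_i').
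\]
The function $\Delta$ is single-valued and locally bounded. By the behaviour of $g$ at infinity it is a polynomial of degree $5$ if $\xi_2\ne0$, and of degree $4$ if $\xi_2=0$. It has at least a double zero at any branch point where $dg=0$.

The functions $g_3'$ and $q=\sqrt\Pi\,(g_2'-g_1')$ are real analytic on $(\alpha_+,\infty)$. Since $g_1'+g_2'+g_3'=0$,
\[
4\Delta=qG,\qquad G=9(g_3')^2\,\Pi-q^2 .
\]
Both $q$ and $G$ vanish at $b$. Since $h_{21}(b)=h_{21}(\beta_-)=0$, the function $q$ has a zero $b'\in(b,\beta_-)$. Since $G(b')\ge0\ge G(\beta_-)$, the function $G$ has a zero in $[b',\beta_-]$. So $\Delta$ has at least four zeros in $[b,\beta_-]$, counted with multiplicity.

It follows that $dg\neq0$ at the branch points $\alpha_+$ and $\beta_+$. On $(\alpha_+,\beta_+)$ all $g_j'$ are real. At the left end $g_2'$ and $g_3'$ tend to infinity with opposite signs, so $g_1'$ lies between them. At the right end $g_3'$ lies between $g_1'$ and $g_2'$ for the same reason. Hence $\Delta$ has a fifth zero in $(\alpha_+,\beta_+)$.

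Therefore $\xi_2\ne0$, which means that $\xi(b)$ is well defined. We return to $\xi_2=1$. Moreover, we have found all zeros of $\Delta$. In particular, the only zeros of $q$ on $[\beta_+,\infty)$ are $b$ and $b'$, they are simple, and $g_3'\ne g_2'$ on $(-\infty,\alpha_+)$.

\emph{Step 3: signs.} By Step 2 the normal derivative of $h_{21}$ has no zero in the interior of $\B$. Near $\beta_\pm$ the function $h_{21}$ is, up to sign, the real part of the square root of a real conformal map. So it has one sign in the slit neighbourhood.

By \eqref{hinf}, $h_{21}$ is therefore negative near $[\beta_-,\infty)$. It has only one critical point in $(b,\beta_-)$, so it is negative on this whole interval. As $q$ has a simple zero at $b$, (iii) follows. By (iii), $h_{21}$ is positive next to the band on the left of $b$, and hence near all of $[\beta_+,b)$. In the same way $h_{32}>0$ near $(-\infty,\alpha_+]$.

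Consequently $g_2'<g_1'<g_3'$ at the left end of $(\alpha_+,\beta_+)$, and $g_2'<g_3'<g_1'$ at the right end. The single simple zero of $\Delta$ in this interval thus belongs to $g_3'-g_1'$. So $h_{21}$ decreases to $0$ and $h_{32}$ increases from $0$ on $(\alpha_+,\beta_+)$. This completes (i) and (ii).

\emph{Step 4: monotonicity.} Differentiate $h$ with respect to $b$ at fixed $\la$, with $\xi=\xi(b)$. Near the branch point, $h=\re\sum_n e_n(\la-b)^{n/2}$ with $e_1=0$ and $e_3\ne0$. Hence $\partial_bh$ is harmonic on $X_b\setminus\{\infty\}$. It is not zero, because it contains the term $-\frac32e_3\re(\la-b)^{1/2}$. At infinity $\partial_bh=\xi'(b)\re k+o(1)$. The maximum principle gives $\xi'(b)\neq0$.

\emph{Step 5: the edges.} Let $b\to\beta_+$ or $b\to\beta_-$. Away from the limit point, $X_b$ becomes the surface of the middle state or of the right state, respectively. The functions $\re g^{(n)}$ stay bounded over a large disc. Otherwise we divide by their maximum modulus, which is attained over the boundary circle. A subsequence then converges to a nonzero bounded harmonic function on the punctured limit surface that vanishes at infinity, which is impossible. So by uniqueness the $\re g^{(n)}$ converge to their genus zero counterparts away from the limit point. We normalize $(\xi_1,\xi_2)$ to unit length with $\xi_2>0$ and pass to the limit.

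As $b\to\beta_+$, the signs found in Step 3 force the limit $(\ka_2^*-\ka_1^*)(\xi_1-\xi_2\ka_3^*)$ of $h_{21}$ to vanish at $\beta_+$. Hence $\xi(b)\to\ka_3^*(\beta_+)$.

As $b\to\beta_-$, the function $q$ converges on a small circle around $\beta_-$, and therefore inside it. Its zeros $b$ and $b'$ merge, while the limit of $\sqrt\Pi$ has only a simple zero. So $g_2'=g_1'$ at $\beta_-$ in the limit. By Step 1, $\xi(b)\to2\mu-4u_+/\mu$ with $\mu=\ka_3^+(\beta_-)$.

Both limits match the adjacent cases in \eqref{speed}. To order them, use $p(\ka)-\alpha=(\ka-c)^2(\ka+2c)$ and $c_+<c_*$:
\begin{align*}
p_*(c_*+c_+)-\alpha_+&=c_+^2(3c_*+c_+)>4c_+^3=\beta_+-\alpha_+,\\
p_+(c_*+c_+)-\alpha_+&=c_*^2(c_*+3c_+)<4c_*^3=\beta_--\alpha_+ .
\end{align*}
Thus $\ka_3^*(\beta_+)<c_*+c_+<\mu<2\mu-4u_+/\mu$, and $\xi(b)$ is increasing in Case III. For $\beta_-\le\beta_+$, continuity and monotonicity can be read off from \eqref{speed}.
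\end{proof}

\section{Model problem}

From now on $\xi=x/t$ varies in a small neighbourhood of a fixed $\xi_0\ge0$ with $\xi_0\ne\xi(\beta_\pm)$, and all estimates are uniform in $\xi$. In Cases II--IV we define $b$ by $\xi(b)=\xi$. In Case I the surface does not depend on $b$, and we fix $b$ by $\xi(b)=\max(\xi_0,\xi(\la_0))$.

\subsection{Deformation steps}
We choose three disjoint lenses $\Omega^0,\Omega^+,\Omega^-$, symmetric about $\R$, which meet $\R$ in
\[
(-\infty,\la_0-\varepsilon),\qquad(\la_0+\varepsilon,b),\qquad(b,\infty).
\]
In Case I the last two intervals are replaced by $(\la_0+\varepsilon,b-\varepsilon)$ and $(b+\varepsilon,\infty)$, and $\Omega^+$ is empty if $b=\la_0$. We take $\varepsilon$ so small that the real points outside the lenses lie in $(\alpha_{\max},\beta_{\min})$ and are not zeros of $a_1a_3$, except possibly for $b$ itself. By Theorem \ref{signs}, \eqref{hinf} and \eqref{g0} we can arrange that, apart from the point $b$,
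\begin{equation}\label{lens}
h_{32}>0\text{ on }\partial\Omega^0,\qquad h_{21}>0\text{ on }\partial\Omega^+,\qquad h_{21}<0\text{ on }\partial\Omega^- .
\end{equation}
Near infinity the boundaries are rays at the angle $\pi/8$ to $\R$. Near $b$ they are the curves $\arg\varsigma=\pm\pi/6,\pm5\pi/6$ in Cases II and III, and $\arg\varsigma=\pm\pi/4,\pm3\pi/4$ in Case IV. We let them depend smoothly on $\xi$.

Put
\[
\hat f_j^+=f_j^+-\frac{S_{1j}}{a_1}f_1^+\quad(j=2,3),\qquad
\hat f_j^-=f_j^--\frac{T_{3j}}{a_3}f_3^-\quad(j=1,2),
\]
and define
\[
M=\begin{cases}
(\psi_1,\hat f_2^+,\hat f_3^+),&\la\in\Omega^0,\\
(f_1^+,f_2^+,\psi_3),&\la\in\Omega^+,\\
(\hat f_1^-,\hat f_2^-,\psi_3),&\la\in\Omega^-,\\
\Psi,&\text{otherwise}.
\end{cases}
\]
Recall that $f^\pm$ is entire in $\ka$, that $a_1\neq0$ in $\Omega^0$, and that $a_3\ne0$ in $\Omega^\pm$. So over each lens the columns of $M$ are the three branches of one holomorphic vector function on $X_b$. In particular, zeros of $a_1a_3$ inside the lenses and resonances at the band edges cause no singularities. We have $\det M=W^-/a_3$ in $\Omega^-$ and $\det M=W^+$ elsewhere.

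Let $E_{ij}$ be the matrix units, and set
\[
d_1=a_1,\qquad d_2=\frac{a_3W^+}{a_1W^-}.
\]
From $F^+=F^-S$ and \eqref{minor} we get $\psi_1=d_1\hat f_1^-+S_{21}\hat f_2^-$, $\psi_2=d_2\hat f_2^-$ and $\psi_3=\hat f_3^++(T_{23}/a_3)\hat f_2^+$. Hence the limits of $M$ from outside and inside the lenses satisfy
\begin{equation}\label{jump}
M_\out=M_\inn\cdot\begin{cases}
\id+(T_{23}/a_3)E_{23},&\la\in\partial\Omega^0,\\
\id-(S_{12}/a_1)E_{12},&\la\in\partial\Omega^+,\\
\diag(d_1,d_2,1)\,\big(\id+(S_{21}/d_2)E_{21}\big),&\la\in\partial\Omega^- .
\end{cases}
\end{equation}
The matrix $M$ has a pole only in Case I with $b=\la_n$. There
\begin{equation}\label{res}
\operatorname{Res}_{\la_n}\psi_2=\gamma_n\psi_1,\qquad \gamma_n=-S_{12}(\la_n)/a_1'(\la_n),
\end{equation}
and $\gamma_n$ is real. It is nonzero by \eqref{minor}. The \emph{model problem} is obtained by dropping the off-diagonal terms in \eqref{jump}.

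\subsection{The scalar factor}
Let $\ell_j=\log d_j$ on $\C\setminus\R$, with the branch for which $\ell_j=O(|\la|^{-1/3})$ at infinity. Let $\Gamma$ be the lift of $\partial\Omega^-$ to sheets 1 and 2, oriented with $\Omega^-$ on its right. Put $\ell=\ell_j$ on sheet $j$. In genus zero and one respectively, define
\[
D=\exp\Big(\frac1{2\pi\I}\int_\Gamma\frac{\ell\,d\ka'}{\ka'-\ka}\Big),\qquad
D=\exp\Big(\frac1{2\pi\I}\int_\Gamma\ell\,\big[\zeta(z'-z)-\zeta(z')\big]dz'\Big).
\]
Then $D_\out=d_jD_\inn$ on sheet $j$ of $\Gamma$. In the coordinate $1/k$ the density $\ell$ is Lipschitz on each arc and vanishes at $\infty$, so $D\to1$ there. In Case III the function $D\E^{\delta\zeta(z)}$ is single-valued, where
\begin{equation}\label{delta}
\delta=\frac1{2\pi\I}\int_\Gamma\ell\,dz=\frac1\pi\im\int_b^{b+\I\infty}\big(\log d_1\,dz_1+\log d_2\,dz_2\big)\in\R .
\end{equation}

By \eqref{nonzero} the density is smooth up to the finite endpoints of $\Gamma$. An arc that starts or ends at such a point contributes to $D$ the power $\mp\ell/(2\pi\I)$ of the local coordinate \cite{Mu}. Now $d_1d_2=a_3W^+/W^-$ and $a_3>0$. So at the real point of $\partial\Omega^-$, the limit of $\im(\ell_1+\ell_2)$ from above is $0,\frac\pi2,-\frac\pi2,0$ in Cases I, II, III, IV. This has the following consequences.
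\begin{itemize}
\item In Case I, $D$ has integer orders $n$ and $-n$ at $\ka_1(b+\varepsilon)$ and $\ka_2(b+\varepsilon)$. We remove them by multiplying $D$ by $\big((\ka-\ka_2(b+\varepsilon))/(\ka-\ka_1(b+\varepsilon))\big)^n$.
\item In Case II, $D_1,D_2=O(|\la-b|^{-1/4})$. In Case III, $D_1,D_2=O(|\la-b|^{1/4})$.
\item In Case IV, $D^{\pm1}$ is bounded. Put $r=(S_{12}/a_1)(b+\I0)$ and $\nu=-\frac1{2\pi}\log(1-|r|^2)$. At $b+\I0$ we have $d_2=\overline{d_1}(1-|r|^2)$. Interchange the labels $1,2$ in the lower half-plane. Then, near $b$ and outside $\Omega^-$,
\begin{equation}\label{Dloc}
D_1/D_2=C_0\,(b-\la)^{2\I\nu}\big(1+O(|\la-b|^{1/2})\big),\qquad C_0\neq0 .
\end{equation}
\end{itemize}

\subsection{The model solution}
In genus zero let $(u^\md,v^\md)$ be the model state, and let $\varphi=\exp(\ka x+(\ka^2-2u^\md)t)$. In Case III put $Y=x+2st+z_b-\delta$ and
\begin{gather}
u^\md=\wp(Y)+s^2,\qquad v^\md=s_0+2s^3-3s\wp(Y),\label{cn}\\
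\varphi=\frac{\sigma(Y-z)\,\sigma(z_b)}{\sigma(z_b-z)\,\sigma(Y)}
\exp\big((x+2st)\zeta(z)+sx+(\wp(z)-s^2)t\big).\notag
\end{gather}
Since $Y\in\omega'+\R$, the functions \eqref{cn} are real and bounded, and $\sigma(Y)\neq0$. The function $\varphi\E^{-\delta\zeta(z)}$ is single-valued, and hence so is $D\varphi$.

In Case I with $b=\la_n$ we modify $\varphi$. Let $\xi_n=\ka_3^*(\la_n)$ and $K_n=(\ka_2^*-\ka_1^*)(\la_n)=(12u_*-3\xi_n^2)^{1/2}$. Put
\begin{gather}
\varphi=\E^{\ka x+(\ka^2-2u_*)t}\Big(1+\frac{Q}{\ka-\ka_2^*(\la_n)}\Big),\qquad
Q=\frac{K_n}{1+C_n\E^{K_n(x-\xi_nt)}},\label{sol}\\
C_n=\frac{K_n\,p_*'(\ka_2^*)D_2}{\gamma_nD_1}\Big|_{\la=\la_n},\qquad
u^\md=u_*+Q_x,\qquad v^\md=v_*+\tfrac32\xi_nQ_x .\notag
\end{gather}
The constant $C_n$ is real and nonzero, and it is chosen so that $D\varphi$ satisfies \eqref{res}. We show in Section 6 that $C_n>0$. Until then we consider only those $(x,t)$ for which $Q$ lies in a fixed bounded set.

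In all cases $\varphi=\E^{kx+k^2t}(1+O(k^{-1}))$ at infinity. Moreover, $\varphi$ satisfies \eqref{recover} with $(u^\md,v^\md)$ in place of $(u,v)$, where $x$-derivatives are taken at fixed $b$. In Case III this follows from \eqref{unif} and $\varphi_x/\varphi=\zeta(Y-z)-\zeta(Y)+\zeta(z)+s$. For \eqref{sol} it follows from $Q_x=Q(Q-K_n)$.

Let $M^\md$ be the matrix whose $j$-th column is $D\cdot(\varphi,\varphi_x,\varphi_{xx})^\top$ on sheet $j$. It solves the model problem. In Cases II and III its first two columns are $O(|\la-b|^{-1/4})$ at $b$.

\begin{lemma}\label{model}
We have $\det M^\md=\det M$. Let $H=\diag(h_1,h_2,h_3)$. Then $M^\md\E^{-tH}$ and its inverse are $O((1+|\la|)^{C})$, uniformly in $t$, as long as $\la$ stays away from $b$ and from the branch points.
\end{lemma}

\begin{proof}
The quotient $\det M^\md/\det M$ has no jumps. At a branch point other than $b$ the numerator vanishes and the denominator has an exact square root zero. There is no pole at $\la_n$, by \eqref{res}. At $b$ the quotient is $O(|\la-b|^{-1/2})$, and at infinity it tends to $1$. So it equals $1$.

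Finally, $\varphi\E^{-tg}$ is either $1$, or the last factor of $\varphi$ in \eqref{sol}, or a smooth $2\omega$-periodic function of $x+2st$. This gives the bound. The bound for the inverse follows from the determinant and $\operatorname{tr}H=0$.
\end{proof}

\section{Parametrix problem}

In Cases II--IV the terms that we dropped are not uniformly small near $b$. Let $U$ be a small disc around $b$. We construct a matrix $M^\loc$ that replaces $M^\md$ in $U$. Only the first two columns are involved, so the classical $2\times2$ special function solutions can be used. We write $\sigma_3=\diag(1,-1)$.

\subsection{Cases II and III}
We use Airy functions (cf.~\cite{DKMVZ}). Put $w=t^{2/3}\varsigma$. Call column 1 \emph{recessive} in Case II, and column 2 in Case III. Call the other one of these two columns \emph{dominant}. By Theorem \ref{signs}(iii), the value of $th$ on the dominant sheet minus its value on the recessive sheet is $\frac43\re w^{3/2}$.

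Let $y_0$ be the recessive column of $M$ in the lens around $w>0$. Let $y_\pm$ be the dominant column in the lens around $w<0$, for $\pm\im w>0$. These three solutions extend holomorphically to $U$. By \eqref{jump} and \eqref{nonzero} they lie in one plane and are pairwise independent. Hence
\[
n_0y_0+n_+y_++n_-y_-=0,
\]
with coefficients that are holomorphic and zero-free in $U$ and do not depend on $x,t$. Up to zero-free factors, the dominant and the recessive column of $M$ for $\pm\im w>0$ are
\[
\begin{array}{ll}
(y_\pm+\tilde n_\pm y_0,\ y_0),& |\arg w|<\pi/6,\\
(y_\pm,\ y_0),& \pi/6<|\arg w|<5\pi/6,\\
(y_\pm,\ y_\mp),& 5\pi/6<|\arg w|<\pi,
\end{array}
\]
with holomorphic $\tilde n_\pm$ independent of $x,t$.

The functions $A_0=\Ai(w)$ and $A_\pm=\E^{\mp2\pi\I/3}\Ai(\E^{\mp2\pi\I/3}w)$ also add up to zero. In the first two columns of $M$, replace each $n_\iota y_\iota$ by $(A_\iota,dA_\iota/dw)^\top$. This gives an invertible $2\times2$ matrix $\mathcal A$ such that $M(\mathcal A\oplus1)^{-1}$ is holomorphic in $U$.

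In each sector every Airy function that occurs is evaluated away from the negative axis. There
\[
\Ai(w)=\frac{w^{-1/4}}{2\sqrt\pi}\,\E^{-\frac23w^{3/2}}\big(1+O(w^{-3/2})\big),
\]
and this formula may be differentiated. So, with the upper sign in Case III and the lower sign in Case II,
\[
\mathcal A=w^{-\sigma_3/4}\big(\mathcal N(\la)+O(w^{-3/2})\big)\E^{\pm\frac23w^{3/2}\sigma_3}.
\]
Here $\mathcal N$ is piecewise holomorphic and independent of $t$, and $\mathcal N^{\pm1}$ is bounded. Let $\mathcal A_0$ be the same expression without the error term. Letting $t\to\infty$ in the jump relations of $\mathcal A$ shows that $\mathcal A_0\oplus1$ has the jumps of $M^\md$. Thus $M^\md(\mathcal A_0\oplus1)^{-1}$ has no jumps in $U$ and is $O(|\la-b|^{-1/2})$. It is therefore holomorphic, and it is invertible by Lemma \ref{model}. We set
\[
M^\loc=M^\md(\mathcal A_0^{-1}\mathcal A\oplus1).
\]
Then $M(M^\loc)^{-1}$ is holomorphic in $U$, and Lemma \ref{model} gives
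\begin{equation}\label{match}
M^\loc(M^\md)^{-1}=\id+O(t^{-1}),\qquad\la\in\partial U .
\end{equation}

\subsection{Case IV}
Put $w=t^{1/2}\varsigma$, and interchange the labels $1,2$ in the lower half of $U$. Then the Vandermonde matrix $\mathcal V$ of the $\ka_j^+$ is holomorphic and invertible in $U$. Consider the matrices
\begin{equation}\label{pc}
\id+\frac{\bar r}{1-|r|^2}E_{21},\qquad \id-rE_{12},\qquad \id-\bar rE_{21},\qquad\id+\frac{r}{1-|r|^2}E_{12}
\end{equation}
on the rays $\arg w=\frac\pi4,\frac{3\pi}4,-\frac{3\pi}4,-\frac\pi4$. They are the values at $b$ of the unipotent factors in \eqref{jump}. In the jumps of $M(M^\md)^{-1}\mathcal V$, the $(1,2)$-entry of such a factor is multiplied by
\[
\frac{D_1}{D_2}\E^{t(g_1-g_2)}=\tau^2(-w)^{2\I\nu}\E^{-\I w^2/2}\big(1+O(|\la-b|^{1/2})\big),
\]
and the $(2,1)$-entry is divided by it. Here we used \eqref{Dloc}. The number $\tau\ne0$ does not depend on $\la$, and $|\tau|$ does not depend on $t$.

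By \eqref{nonzero} we have $|r|<1$. The parabolic cylinder solution of \cite{DZ}, in the variable $-w$, is a bounded $2\times2$ matrix $Z(w)=\id+O(w^{-1})$ with determinant one. Its jumps $Z_\inn^{-1}Z_\out$ are the matrices \eqref{pc}, conjugated by $(-w)^{\I\nu\sigma_3}\E^{-\I w^2\sigma_3/4}$. We set
\[
M^\loc=\mathcal V\big(\tau^{\sigma_3}Z\tau^{-\sigma_3}\oplus1\big)\mathcal V^{-1}M^\md .
\]
Then \eqref{match} holds with the error $O(t^{-1/2})$. The matrix $M(M^\loc)^{-1}$ is bounded in $U$. Its jumps differ from $\id$ by $O(|\la-b|^{1/2}\E^{-ct|\la-b|^2})$, which is $O(t^{-1/4})$ in $L^\infty$ and $O(t^{-1/2})$ in $L^2$.

\section{Main result}

\begin{theorem}\label{main}
Assume (A1) and (A2), and let $(u,v)$ be the global solution from Theorem \ref{prelim}. As $t\to\infty$, the following holds uniformly for $\xi=x/t$ in compact subsets of the indicated intervals.
\begin{enumerate}[(I)]
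\item For $\xi\in[0,\xi(\beta_{\min}))$ and some $c>0$,
\[
u=u_*-\sum_nU_n+O(\E^{-ct}),\qquad v=v_*-\frac32\sum_n\xi_nU_n+O(\E^{-ct}).
\]
The sums run over the zeros of $a_1$, the constants $C_n$ in \eqref{sol} are positive, and
\[
U_n=\tfrac14K_n^2\sech^2\big(\tfrac12K_n(x-\xi_nt)+\tfrac12\log C_n\big).
\]
\item If $\beta_-<\beta_+$, then for $\xi\in(2c_*,2c_+)$,
\[
u=\tfrac14\xi^2+O(t^{-1}),\qquad v=\alpha_++\tfrac14\xi^3+O(t^{-1}).
\]
\item If $\beta_+<\beta_-$, put $\mu=\ka_3^+(\beta_-)$. For $\xi\in(\ka_3^*(\beta_+),\,2\mu-4u_+/\mu)$ there is exactly one $b\in(\beta_+,\beta_-)$ with $\xi(b)=\xi$, and
\begin{align*}
u&=s^2+\wp(x+2st+z_b-\delta)+O(t^{-1}),\\
v&=s_0+2s^3-3s\,\wp(x+2st+z_b-\delta)+O(t^{-1}).
\end{align*}
Here $\wp,s,s_0,z_b$ belong to the surface $X_b$, and $\delta$ is given by \eqref{delta}.
\item For $\xi\in(\xi(\beta_{\max}),\infty)$ we have $(u,v)=(u_+,v_+)+O(t^{-1/2})$.
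\end{enumerate}
The asymptotics for $\xi\le0$ follow by the reflection \eqref{refl}. The left wave is a rarefaction if $\alpha_-<\alpha_+$ and a shock if $\alpha_->\alpha_+$.
\end{theorem}

The rest of this section contains the proof. By compactness it suffices to work near one $\xi_0$, as in Section 4.

\subsection{Singular integral equation}
Let $R=M(M^\md)^{-1}$ outside $U$ and $R=M(M^\loc)^{-1}$ in $U$, where $U=\emptyset$ in Case I. On the cuts of $X_b$ both factors undergo the same permutation of columns, so $R$ has no jump there. At the branch points other than $b$ it has at most a square root singularity, which is removable. By \eqref{res} it is holomorphic at $\la_n$. So $R$ is locally bounded, and its only jumps, $R_+=R_-J$, are on the contour $\Sigma$ formed by $\partial U$ and the boundaries of the lenses.

By \eqref{jump} and Lemma \ref{model}, $J-\id$ is bounded outside $\overline U$ by $C\exp(C|\la|^{1/3})$ times $\E^{-th_{32}}$, $\E^{-th_{21}}$ or $\E^{th_{21}}$ on $\partial\Omega^0$, $\partial\Omega^+$ or $\partial\Omega^-$. By \eqref{lens} and \eqref{hinf} this is $O(\exp(-ct(1+|\la|^{2/3})))$. Together with Section 5, this shows that $\mathsf w=J^{-1}-\id$ satisfies
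\[
\|\mathsf w\|_{L^\infty}\to0,\qquad\|(1+|\la|)\mathsf w\|_{L^1\cap L^2}=O(\epsilon_t),
\]
where $\epsilon_t=\E^{-ct},t^{-1},t^{-1},t^{-1/2}$ in Cases I, II, III, IV.

Let $\mathcal C$ be the Cauchy operator of $\Sigma$. Its boundary value $\mathcal C_-$ is bounded on $L^2(\Sigma)$, uniformly in $\xi$. For large $t$ the equation
\[
\phi-\mathcal C_-(\mathsf w\phi)=\mathcal C_-\mathsf w
\]
is solved by a Neumann series, and $\|\phi\|_{L^2}=O(\epsilon_t)$. The matrix $N=\id+\mathcal C(\mathsf w(\id+\phi))$ satisfies $N_+=J^{-1}N_-$. Moreover,
\begin{equation}\label{N}
N(\la_0)=\id+O(\epsilon_t),\qquad N^{-1}=\id+\frac{R_1}{\la}+O(\la^{-2})\quad(\la\to\pm\I\infty),
\end{equation}
with $R_1=O(\epsilon_t)$.

\subsection{Behaviour at infinity}
The rows of $M$ grow at different rates, so $R$ is not normalized at infinity. The following lemma is a sufficient substitute.

\begin{lemma}\label{liouville}
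The matrix $P=RN$ does not depend on $\la$. It is lower triangular with unit diagonal.
\end{lemma}

\begin{proof}
Fix $(x,t)$. The matrix $P$ has locally square integrable boundary values and no jump, so it is entire. For large $\la$ we have $R=O(\exp C|\la|^{2/3})$ and $N=O(1+\operatorname{dist}(\la,\Sigma)^{-1/2})$. By the mean value property, $P$ has order at most $2/3$.

Let $\Lambda=\diag(1,|\la|^{1/3},|\la|^{2/3})$. On the imaginary axis, Lemma \ref{infty} and the corresponding property of $D\varphi$ give $R=\Lambda(\id+o(1))\Lambda^{-1}$. So there
\[
P=\Lambda(\id+o(1))\Lambda^{-1}+o(1)=O(|\la|^{2/3}).
\]
The Phragm\'en--Lindel\"of theorem extends the last bound to both half-planes. Hence $P$ is constant, and the same formula shows that it has the stated form.
\end{proof}

\subsection{Reconstruction of the solution}
For large imaginary $\la=k^3$ we have $\Psi=PN^{-1}M^\md$. Take the third column, and put
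\[
(n_1,n_2,n_3)^\top=\big(\id+R_1k^{-3}+O(k^{-6})\big)\,(1,\varphi_x/\varphi,\varphi_{xx}/\varphi)^\top .
\]
Since $\varphi$ satisfies \eqref{recover} with bounded $u^\md$ and $v^\md$,
\begin{align*}
n_2/n_1&=k+e_1+(u^\md+e_2)k^{-1}+O(k^{-2}),\\
n_3/n_1&=k^2+e_3k+2u^\md+e_4-(\tfrac23v^\md+e_5)k^{-1}+O(k^{-2}),
\end{align*}
where all $e_i$ are $O(\epsilon_t)$. By Lemma \ref{liouville},
\[
\frac{\psi_{3,x}}{\psi_3}=P_{21}+\frac{n_2}{n_1},\qquad
\frac{\psi_{3,xx}}{\psi_3}=P_{31}+P_{32}\frac{n_2}{n_1}+\frac{n_3}{n_1}.
\]
Compare this with \eqref{recover}. The coefficient of $k$ in the second equation gives $P_{32}=-e_3$. The coefficients of $k^{-1}$ then give
\begin{equation}\label{final}
u=u^\md+O(\epsilon_t),\qquad v=v^\md+O(\epsilon_t).
\end{equation}
This proves (II), (III) and (IV).

It remains to show that $C_n>0$. Suppose that $C_n<0$. Then there is a line $x=\xi_nt+\mathrm{const}$ on which $Q$ is a finite constant larger than $\ka_2^*(\la_n)-\ka_1^*(\la_0)>0$. All our estimates hold on this line. By \eqref{sol}, $\varphi\E^{-th}$ is a negative constant there at $\ka=\ka_1^*(\la_0)$. Also $D_1(\la_0)>0$, because $D_1$ is real and zero-free on $(-\infty,\la_0]$ and tends to $1$ at $-\infty$. By \eqref{N} and Lemma \ref{liouville}, the first row of $R(\la_0)$ is $(1,0,0)+O(\epsilon_t)$. Hence $f_1^+(x,t,\la_0)<0$ for large $t$, which contradicts Theorem \ref{prelim}(ii).

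So $C_n>0$, the function $Q$ is bounded for all $(x,t)$, and $Q_x=-U_n$. As $U_n$ is exponentially small away from $\xi=\xi_n$, part (I) follows from \eqref{final}. This finishes the proof of Theorem \ref{main}. \qed

\section{Discussion}

The middle state is given by the invariants $(\alpha_+,\beta_-)$ for shocks as well as for rarefactions. Thus the rule of \cite{GM}, which replaces the Rankine--Hugoniot conditions, is exact for \eqref{bsq} at every amplitude allowed by (A2). The edges of the waves and the modulation parameters depend only on the two states. The profile that joins them enters the leading term only through the solitons and the phase \eqref{delta}. The cases $\alpha_+=\alpha_-$ and $\beta_+=\beta_-$ are included. So Theorem \ref{main} also describes single waves, and compactly supported perturbations of one state that satisfy (A2).

Several questions are not treated here. We do not describe the transition layers along the rays $\xi=\xi(\beta_\pm)$ and their counterparts for $x<0$. Assumption (A1) makes the Jost solutions entire, and data with slowly decaying tails would require analytic approximation of the scattering matrix. Finally, we make no claim about data that violate (A2), and in particular none about states with $\alpha_{\max}\ge\beta_{\min}$.

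\appendix

\section{Global existence}

We prove parts (i) and (ii) of Theorem \ref{prelim}. Write $W(f,g)=fg_x-f_xg$.

\begin{lemma}\label{fact}
There is $\la_0\in(\alpha_{\max},\beta_{\min})$ such that, for $t=0$ and $\la=\la_0$,
\begin{equation}\label{pos}
f_1^+>0\ \text{ and }\ W(f_1^+,f_2^+)>0\ \text{ on }\R,\qquad a_1a_3\ne0 .
\end{equation}
Property \eqref{pos} persists under small changes of $\la_0$, and under small changes of $v_0$ on a fixed compact set. It implies that
\begin{equation}\label{miura}
L-\la_0=(\partial_x-m_3)(\partial_x-m_2)(\partial_x-m_1),\qquad m_1+m_2+m_3=0,
\end{equation}
with smooth real $m_j$ that tend to $\ka_j^\pm(\la_0)$ exponentially fast, with all derivatives.
\end{lemma}

\begin{proof}
Choose $\la_0$ in the interval of (A2) with $a_1a_3\neq0$. Let $\mathcal K(\cdot,y)$ be the solution with Cauchy data $(0,0,1)$ at $y$. By disconjugacy, $\mathcal K(x,y)>0$ for $x\ne y$. For large $y$,
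\begin{equation}\label{cauchy}
\mathcal K(x,y)=\sum_j\frac{\E^{-\ka_j^+y}}{p_+'(\ka_j^+)}f_j^+(x).
\end{equation}
Letting $y\to\infty$ gives $f_1^+\ge0$. Suppose that $f_1^+(x_0)=0$. Take $y$ large and $\varepsilon>0$ small. Then $f_1^+-\varepsilon\mathcal K(\cdot,y)$ has two zeros near $x_0$. It has a third one further to the right, because it is negative near $+\infty$. This is impossible, so $f_1^+>0$.

The adjoint equation has the same form, with $v-\la$ replaced by $\la-v$, and it is also disconjugate \cite{C1}. Its first Jost solution at $+\infty$ is a positive multiple of $W(f_1^+,f_2^+)$. This proves \eqref{pos}.

As $x\to-\infty$ we have $f_1^+\sim a_1\E^{\ka_1^-x}$. By \eqref{minor}, $W(f_1^+,f_2^+)$ is asymptotic to a positive multiple of $a_3\E^{-\ka_3^-x}$. This gives the persistence. The factorization holds with $m_1=\partial_x\log f_1^+$ and $m_3=-\partial_x\log W(f_1^+,f_2^+)$.
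\end{proof}

\begin{remark}\label{examples}
Conversely, let $\la_0\in(\alpha_{\max},\beta_{\min})$. Take any smooth real $m_j$ with sum zero that equal $\ka_j^\pm(\la_0)$ for large $\pm x$. Then \eqref{miura} defines data satisfying (A1) and \eqref{pos}. By persistence, $L-\la$ has a real factorization for all real $\la$ near $\la_0$. Rolle's theorem gives (A2).
\end{remark}

We evolve $m=(m_1,m_2,m_3)$ by the modified Boussinesq system \cite{FG}, with indices modulo $3$:
\begin{equation}\label{mbsq}
\partial_tm_j=\partial_x\big(\tfrac13\partial_x(m_{j-1}-m_{j+1})+m_j^2-\tfrac13|m|^2\big).
\end{equation}
Put $L_j=\partial_x-m_j$ and $B_j=\partial_x^2-\frac23(m_j-m_{j-1})_x-\frac13|m|^2$. Then \eqref{mbsq} is equivalent to $\partial_tL_j=B_{j+1}L_j-L_jB_j$. Hence $L_t=[B_1,L]$ for the operator \eqref{miura}. Its coefficients
\begin{equation}\label{uv}
3u=(m_1-m_3)_x+\tfrac12|m|^2,\qquad v=\la_0+\tfrac12m_{2,xx}+\mathfrak b(m,m_x)-m_1m_2m_3,
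\end{equation}
where $\mathfrak b$ is bilinear, therefore solve \eqref{bsq}.

On the plane $\sum m_j=0$, system \eqref{mbsq} reads $m_t=\mathcal Jm_{xx}+(\nabla\mathcal G(m))_x$. Here $\mathcal J$ is a constant skew-symmetric matrix and $\mathcal G=\frac13\sum m_j^3$. This is a symmetric hyperbolic system plus a skew-adjoint term. The energy method \cite{Ka} gives a local solution with $\tilde m=m-m(\cdot,0)$ in every $H^n$. It can be continued as long as $\|\tilde m\|_{H^2}$ stays bounded. We now bound this norm on an arbitrary bounded time interval.

In $\frac{d}{dt}\|\tilde m\|_2^2$ the terms cubic in $\tilde m$ form a total derivative. After an integration by parts the remaining terms are $O(1+\|\tilde m\|_2^2)$. So $\|\tilde m\|_2$ is bounded. By \eqref{uv} and $L^1\subset H^{-1}$, the function $\tilde u=u-u_0$ is bounded in $H^{-1}$.

Next put $\tilde v=v-v_0$ and
\[
\mathcal E=\int_\R\big(\tilde v^2+\tfrac34\tilde u_x^2+3\tilde u^3+9u_0\tilde u^2\big)dx .
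\]
Up to fixed terms in $C_c^\infty(\R)$, system \eqref{bsq} reads $\tilde u_t=-\frac13\partial_x(\delta\mathcal E/\delta\tilde v)$, $\tilde v_t=-\frac13\partial_x(\delta\mathcal E/\delta\tilde u)$. Hence $\mathcal E'\le C(1+\|\tilde u\|_2^2+\|\tilde v\|_2^2)$. By interpolation,
\[
\|\tilde u\|_2^2\le\|\tilde u\|_{H^{-1}}\|\tilde u\|_{H^1},\qquad
\|\tilde u\|_3^3\le C\|\tilde u\|_{H^{-1}}^{5/4}\|\tilde u\|_{H^1}^{7/4}.
\]
So $\mathcal E\ge\|\tilde v\|_2^2+\frac12\|\tilde u\|_{H^1}^2-C$, and Gronwall's inequality bounds $(\tilde u,\tilde v)$ in $H^1\times L^2$. Finally, solve \eqref{uv} for $m_{xx}$. The Gagliardo--Nirenberg inequalities give
\[
\|\tilde m_{xx}\|_2\le C\big(1+(1+\|\tilde m\|_\infty)\|\tilde m_x\|_2+\|\tilde m\|_\infty^2\big)\le C\big(1+\|\tilde m\|_{H^2}^{3/4}\big).
\]
Thus $\|\tilde m\|_{H^2}$ is bounded and the solution is global.

The system for $(\tilde u,\tilde v)$ is semilinear in $H^1\times L^2$ with a locally Lipschitz nonlinearity, which gives uniqueness. This proves (i). By \eqref{mbsq} the form $m_1\,dx+(m_{1,x}+m_1^2-2u)\,dt$ is closed. The exponential of a suitable primitive solves \eqref{lax} at $\la_0$ and equals $f_1^+$ at $t=0$. This proves (ii).

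\section{The discrete spectrum}

We prove part (iii) of Theorem \ref{prelim}, using only \eqref{pos}. For $t=0$ consider on $[-y,y]$ the problem
\[
L\psi=\la\psi,\qquad\psi(y)=\psi_x(y)=0,\qquad(L_2L_1\psi)(-y)=0 .
\]
By \eqref{miura} it is equivalent to $\psi=(\la-\la_0)G_1G_2G_3\psi$. Here $G_j$ is the Volterra operator with kernel $\exp\int_{x'}^xm_j$, restricted to $x'>x$ for $j=1,2$ and to $x'<x$ for $j=3$.

Approximating the kernel by step functions exhibits $G_j$ as a norm limit of matrices. Each of them is a triangular matrix of ones, multiplied on both sides by positive diagonal matrices. All minors of these matrices are nonnegative, and the same holds for their products. Such matrices have only nonnegative eigenvalues \cite{GK}. Hence the compact operator $G_1G_2G_3$ has its spectrum in $[0,\infty)$. In other words,
\[
\la\mapsto p_+'(\ka_1^+)\,\E^{(\ka_1^++\ka_1^-)y}\,\big(L_2L_1\mathcal K(\cdot,y)\big)(-y)
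\]
has no zeros in $\C\setminus[\la_0,\infty)$, where $\mathcal K$ is now taken at $\la$. On this domain $\re\ka_1^\pm<\re\ka_2^\pm$. So by \eqref{cauchy} the function converges locally uniformly, as $y\to\infty$, to
\[
a_1(\la)\big(\ka_1^-(\la)-\ka_1^-(\la_0)\big)\big(\ka_1^-(\la)-\ka_2^-(\la_0)\big).
\]
By Hurwitz's theorem and \eqref{pos}, all zeros of $a_1$ lie in $(\la_0,\beta_{\min})$. They are finite in number, because $a_1$ is meromorphic in $\sqrt{\beta_{\min}-\la}$ near $\beta_{\min}$.

For $a_3$ we interchange the two endpoints. The three Volterra operators then change direction, and $\la-\la_0$ becomes $\la_0-\la$. So the zeros of $a_3$ lie in $(\alpha_{\max},\la_0)$.

Suppose finally that $\la_n$ is a multiple zero of $a_1$. Replace $v_0$ by $v_0+\epsilon\chi$ with a real $\chi\in C_c^\infty(\R)$. Variation of constants gives
\[
\partial_\epsilon a_1(\la_n)\big|_{\epsilon=0}=\frac1{W^-}\int_\R\chi\,f_1^+\,W(f_2^-,f_3^-)\,dx,
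\]
and we choose $\chi$ so that this is nonzero. Near $(\la_n,0)$ the zero set of $a_1$ is then the graph of a real analytic function $\epsilon(\la)$ with a multiple zero at $\la_n$. Such a function takes small real values at nonreal points. So for some arbitrarily small real $\epsilon$ the perturbed $a_1$ has a nonreal zero. But the perturbed data still satisfy \eqref{pos}, which contradicts what we have just proved. Hence all zeros are simple.

\begin{thebibliography}{99}
\bibitem{AELT} K. Andreiev, I. Egorova, T. L. Lange and G. Teschl, \emph{Rarefaction waves of the Korteweg--de Vries equation via nonlinear steepest descent}, J. Differential Equations 261 (2016).
\bibitem{BDT} R. Beals, P. Deift and C. Tomei, \emph{Direct and Inverse Scattering on the Line}, Amer. Math. Soc., 1988.
\bibitem{CL1} C. Charlier and J. Lenells, \emph{The ``good'' Boussinesq equation: a Riemann--Hilbert approach}, Indiana Univ. Math. J. 71 (2022).
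\bibitem{CL2} C. Charlier and J. Lenells, \emph{On Boussinesq's equation for water waves}, arXiv:2204.02365.
\bibitem{CLW} C. Charlier, J. Lenells and D.-S. Wang, \emph{The ``good'' Boussinesq equation: long-time asymptotics}, Anal. PDE 16 (2023).
\bibitem{C1} W. A. Coppel, \emph{Disconjugacy}, Lecture Notes in Math. 220, Springer, 1971.
\bibitem{C2} W. A. Coppel, \emph{Dichotomies in Stability Theory}, Lecture Notes in Math. 629, Springer, 1978.
\bibitem{D} P. Deift, \emph{Some open problems in random matrix theory and the theory of integrable systems}, Contemp. Math. 458 (2008).
\bibitem{DKMVZ} P. Deift, T. Kriecherbauer, K. T.-R. McLaughlin, S. Venakides and X. Zhou, \emph{Strong asymptotics of orthogonal polynomials with respect to exponential weights}, Comm. Pure Appl. Math. 52 (1999).
\bibitem{DTT} P. Deift, C. Tomei and E. Trubowitz, \emph{Inverse scattering and the Boussinesq equation}, Comm. Pure Appl. Math. 35 (1982).
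\bibitem{DVZ} P. Deift, S. Venakides and X. Zhou, \emph{The collisionless shock region for the long-time behavior of solutions of the KdV equation}, Comm. Pure Appl. Math. 47 (1994).
\bibitem{DZ} P. Deift and X. Zhou, \emph{A steepest descent method for oscillatory Riemann--Hilbert problems}, Ann. of Math. 137 (1993).
\bibitem{EGKT} I. Egorova, Z. Gladka, V. Kotlyarov and G. Teschl, \emph{Long-time asymptotics for the Korteweg--de Vries equation with step-like initial data}, Nonlinearity 26 (2013).
\bibitem{EPT} I. Egorova, M. Piorkowski and G. Teschl, \emph{Asymptotics of KdV shock waves via the Riemann--Hilbert approach}, Indiana Univ. Math. J. 73 (2024).
\bibitem{El} G. A. El, \emph{Resolution of a shock in hyperbolic systems modified by weak dispersion}, Chaos 15 (2005).
\bibitem{FST} G. E. Falkovich, M. D. Spector and S. K. Turitsyn, \emph{Destruction of stationary solutions and collapse in the nonlinear string equation}, Phys. Lett. A 99 (1983).
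\bibitem{FG} A. P. Fordy and J. Gibbons, \emph{Factorization of operators II}, J. Math. Phys. 22 (1981).
\bibitem{GK} F. R. Gantmacher and M. G. Krein, \emph{Oscillation Matrices and Kernels and Small Vibrations of Mechanical Systems}, AMS Chelsea, 2002.
\bibitem{GGJM} M. Girotti, T. Grava, R. Jenkins and K. T.-R. McLaughlin, \emph{Rigorous asymptotics of a KdV soliton gas}, Comm. Math. Phys. 384 (2021).
\bibitem{GM} A. V. Gurevich and A. P. Meshcherkin, \emph{Expanding self-similar discontinuities and shock waves in dispersive hydrodynamics}, Sov. Phys. JETP 60 (1984).
\bibitem{GP} A. V. Gurevich and L. P. Pitaevskii, \emph{Nonstationary structure of a collisionless shock wave}, Sov. Phys. JETP 38 (1974).
\bibitem{H} P. Hartman, \emph{Principal solutions of disconjugate $n$-th order linear differential equations}, Amer. J. Math. 91 (1969).
\bibitem{J} R. Jenkins, \emph{Regularization of a sharp shock by the defocusing nonlinear Schr\"odinger equation}, Nonlinearity 28 (2015).
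\bibitem{Ka} T. Kato, \emph{Quasi-linear equations of evolution, with applications to partial differential equations}, Lecture Notes in Math. 448, Springer, 1975.
\bibitem{KM} V. Kotlyarov and A. Minakov, \emph{Riemann--Hilbert problem to the modified Korteweg--de Vries equation: long-time dynamics of the steplike initial data}, J. Math. Phys. 51 (2010).
\bibitem{Kr} I. M. Krichever, \emph{Method of averaging for two-dimensional ``integrable'' equations}, Funct. Anal. Appl. 22 (1988).
\bibitem{Lev} C. D. Levermore, \emph{The hyperbolic nature of the zero dispersion KdV limit}, Comm. Partial Differential Equations 13 (1988).
\bibitem{Le} A. Yu. Levin, \emph{Non-oscillation of solutions of the equation $x^{(n)}+p_1(t)x^{(n-1)}+\dots+p_n(t)x=0$}, Russian Math. Surveys 24 (1969).
\bibitem{LS} H. Lundmark and J. Szmigielski, \emph{Degasperis--Procesi peakons and the discrete cubic string}, Int. Math. Res. Pap. (2005).
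\bibitem{Mu} N. I. Muskhelishvili, \emph{Singular Integral Equations}, Noordhoff, 1953.
\bibitem{P} M. Piorkowski, \emph{Parametrix problem for the Korteweg--de Vries equation with steplike initial data}, J. Differential Equations 375 (2023).
\bibitem{WZ} D.-S. Wang and X. Zhu, \emph{Long-time asymptotics of the good Boussinesq equation and its modified version: Painlev\'e region}, arXiv:2511.13382.
\bibitem{Z} V. E. Zakharov, \emph{On stochastization of one-dimensional chains of nonlinear oscillators}, Sov. Phys. JETP 38 (1974).
\end{thebibliography}

\end{document}
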